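\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{recollection}[subsection]{Recollection}
\newtheorem{construction}[subsection]{Construction}
\newtheorem{notation}[subsection]{Notation}
\numberwithin{equation}{subsection}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\bF}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Bun}{Bun}
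\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\title[Smooth geometric origin on affine curves]{Smooth geometric origin for local systems on affine curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every irreducible $\ell$-adic local system with finite order determinant on a smooth affine curve over a finite field occurs, up to Tate twist, in the cohomology of a smooth projective family over the whole curve. L.~Lafforgue's theorem gives such a family over an unspecified dense open subset. It follows that on affine curves over $\overline{\bF}_p$, geometric origin is equivalent to smooth geometric origin in the sense of Langer and Simpson. As an application, an irreducible piece of the cohomology of a smooth projective variety over a global function field, unramified outside a nonempty finite set of places, occurs up to Tate twist in a variety with good reduction outside that set.
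\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $U$ be a smooth connected curve over a finite field of characteristic $p$, and let $\ell\neq p$ be a prime. Let $\cL$ be an irreducible $\Ql$-local system on $U$ whose determinant has finite order. By the work of Drinfeld \cite{Dr1,Dr2} in rank two and of L.~Lafforgue \cite{L2} in general, $\cL$ is \emph{of geometric origin}: there are a dense open subset $U_0\subset U$ and a smooth projective morphism $f:Y\to U_0$ such that $\cL|_{U_0}$ is a subquotient of a Tate twist of some $R^if_*\Ql$. The subset $U_0$ is not under control. The family $Y$ comes from an alteration of the generic fibre of a stack of shtukas, and it may degenerate at points where $\cL$ is unramified.

Langer and Simpson \cite{LS} call a local system \emph{smoothly of geometric origin} if it occurs in a smooth projective family over the entire base. Working over $\mathbb C$, they point out that it is unclear whether geometric origin should imply smooth geometric origin, and that Katz's construction of rigid local systems does not give it. Over a finite field, the question asks for a converse to the smooth and proper base change theorem: is unramified cohomology always accounted for by a variety with good reduction? The answer is positive for local systems in the $H^1$ of abelian varieties, by the N\'eron--Ogg--Shafarevich criterion. Moduli spaces attached to division algebras also provide smooth projective families \cite{LRS}, but they only see local systems satisfying restrictive conditions at the ramified places.

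We answer the question for all affine curves over finite fields, with no condition on the rank or the ramification.

\begin{thm}[see \ref{proof_arith}]\label{thm_1}
Let $U$ be a smooth connected affine curve over a finite field. Let $\cL$ be an irreducible $\Ql$-local system on $U$ whose determinant has finite order. Then there are a smooth projective morphism of schemes $f:Y\to U$, an integer $j$ and an injection
$$\cL\hookrightarrow R^{2j}f_*\Ql(j).$$
\end{thm}

Over the algebraic closure, the dimension of the family depends only on the rank.

\begin{thm}[see \ref{proof_geom}]\label{thm_2}
Let $U$ be a smooth connected affine curve over $\overline{\bF}_p$, and let $\cL$ be a semisimple $\Ql$-local system of rank $r\geq 1$ on $U$. The following are equivalent.
\begin{enumerate}
\item There are a dense open subset $U_0\subset U$ and a smooth projective morphism $f:Y\to U_0$ such that $\cL|_{U_0}$ is a subquotient of $\bigoplus_i R^if_*\Ql$.
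\item The isomorphism class of $\cL$ is fixed by the Frobenius of some model of $U$ over a finite field.
\item There is a smooth projective morphism $f:Y\to U$ of relative dimension $2r-2$ such that $\cL$ is a direct summand of $R^{2r-2}f_*\Ql$.
\end{enumerate}
\end{thm}

In terms of Galois representations, we obtain the following good reduction statement.

\begin{cor}[see \ref{proof_arith}]\label{cor_1}
Let $K$ be a global function field of characteristic $p$ and let $\Sigma$ be a nonempty finite set of places of $K$. Let $V$ be a smooth projective variety over $K$. Let $M$ be an irreducible subquotient of $H^i(V_{\overline K},\Ql)$ which is unramified outside $\Sigma$. Then there are a smooth projective scheme $Y$ over the ring of $\Sigma$-integers and an integer $j$ such that $M$ embeds in $H^{i+2j}(Y_{\overline K},\Ql(j))$.
\end{cor}

\begin{rem}
We do not settle the case of a projective curve. There, Theorem \ref{thm_1} gives a family which is smooth outside one closed point, and this point can be prescribed. The step which fails on a projective curve is Lemma \ref{skolem}. Our method says nothing about the question over $\mathbb C$.
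\end{rem}

\subsection*{On the proof of Theorem \ref{thm_2}}
After a finite \'etale cover, $\cL$ has unipotent monodromy at infinity, so it is seen by shtukas with Iwahori level. We need a compactification of the stack of these shtukas which is smooth over $U\times U$ and has a projective coarse space. Compactifications were constructed by Drinfeld \cite{Dr2} and L.~Lafforgue \cite{L1,L2}, and through geometric invariant theory by Ngo Dac \cite{ND}; see also \cite{Sht}. They are Artin stacks, with finite stabilizers which need not be reduced.

We give an independent construction which has both properties. It is short because we are free to enlarge the field of constants $\bF_q$. Blowing up Harder--Narasimhan strata turns the Hecke correspondence into a self-correspondence of a bounded open substack of the stack of parabolic bundles. This correspondence is projective over its source and smooth over its target (Proposition \ref{correspondence}). For large $q$, its intersection with the graph of Frobenius is stable in the sense of invariant theory, and it is proper by the Banach fixed point theorem (Theorem \ref{fixed}). The truncation has to be chosen before $q$. The excursion operators of V.~Lafforgue show that a single truncation detects $\cL$ for all $q$ (Proposition \ref{occurs}).

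To pass from the stack to a scheme, we take linear sections of an auxiliary projective family, following Kresch and Vistoli \cite{KV}. A general section has singular fibres over finitely many points of $U$. An unramified Skolem theorem due to Tamagawa \cite{Ta} provides, over a finite \'etale cover of $U$, a section with no singular fibre.

\subsection*{Linear overview}
Section \ref{sec_fixed} treats the Frobenius fixed points of an abstract correspondence. Section \ref{sec_shtukas} constructs the correspondence which compactifies shtukas. Section \ref{sec_cohomology} locates $\cL$ in their cohomology. Section \ref{sec_slicing} replaces stacks by schemes. The results stated above are proved in Section \ref{sec_proofs}.

\begin{notation}
We use the following conventions.
\begin{itemize}
\item We put $k=\overline{\bF}_p$. Schemes and stacks are over $k$ unless otherwise stated. A local system is a lisse $\Ql$-sheaf. Fibres of morphisms need not be connected.
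\item For a stack defined over $\bF_q$, we write $F$ for its $k$-linear Frobenius endomorphism relative to $\bF_q$.
\item A Weil $q$-number of weight $w\in\mathbb Z$ is an algebraic number which is a unit outside $p$ and whose complex absolute values all equal $q^{w/2}$.
\end{itemize}
\end{notation}

\section{Frobenius fixed points of a correspondence}\label{sec_fixed}

\subsection{Setting}\label{setting}
Put $G=\GL_N$ with $N\geq 1$. Let $R$ be a smooth quasi-affine $G$-scheme of finite type, defined together with its action over $\bF_{q_0}$. Put $\cM=[R/G]$, and let $\cE$ be the vector bundle on $\cM$ whose frame bundle is $R$. Let $S$ be a smooth connected affine scheme. Let $\Gamma$ be an algebraic stack over $S$ with two morphisms $a,b:\Gamma\to\cM$. We assume the following.
\begin{enumerate}
\item[(C1)] The morphism $\Gamma\to\cM\times S$ given by $a$ is representable and proper, and has a relatively ample line bundle.
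\item[(C2)] The morphism $\Gamma\to\cM\times S$ given by $b$ is smooth of relative dimension $n\geq0$.
\item[(C3)] For every discrete valuation ring $\cO$ over $k$, every point of $\cM$ with values in the fraction field of $\cO$ extends to an $\cO$-point.
\end{enumerate}
For a power $q$ of $q_0$, let $Z$ be the stack of points $\gamma$ of $\Gamma$ endowed with an isomorphism $F(a(\gamma))\simeq b(\gamma)$.

Let $\widetilde\Gamma$ be the scheme classifying a point of $\Gamma$ with frames of $a^*\cE$ and $b^*\cE$. It carries an action of $G\times G$ and two maps $\tilde a,\tilde b:\widetilde\Gamma\to R$. Let $W\subset\widetilde\Gamma$ be the closed subscheme defined by $\tilde b=F\circ\tilde a$. Then $Z=[W/G]$, where $g\in G$ acts through $(g,F(g))$.

The purpose of this section is to prove the following theorem.

\begin{thm}\label{fixed}
For every large enough power $q$ of $q_0$, the following hold.
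\begin{enumerate}
\item $Z$ is smooth over $S$ of relative dimension $n$.
\item $G$ acts properly on $W$.
\item For every projective $G$-variety $\Pi$ with a linearized ample line bundle, the geometric quotient $(W\times\Pi)/G$ exists and is projective over $S$.
\end{enumerate}
\end{thm}

\begin{construction}\label{embedding}
Let $\cN$ be a relatively ample line bundle as in (C1). Since $R\times S$ is quasi-affine, $\cN$ becomes ample on the scheme $\Gamma\times_{a,\cM}R$. After replacing $\cN$ by a power, the bundle $(b^*\cE\oplus\cO)^\vee\otimes\cN$ is generated on this scheme by a finite dimensional $G$-module of sections. Let $Q$ be the dual module, and let $Q(a^*\cE)$ be the associated vector bundle. We get a locally split injection
\begin{equation}\label{iota}
\iota:(b^*\cE\oplus\cO)\otimes\cN^{-1}\hookrightarrow Q(a^*\cE)
\end{equation}
on $\Gamma$. Choose $c\geq1$ such that the matrix coefficients of $g\in G$ on $Q$ are polynomials of degree at most $c$ in the entries of $g$ and $g^{-1}$. None of these data depend on $q$. For the rest of the section we assume
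\begin{equation}\label{qlarge}
q>(N+1)c.
\end{equation}
\end{construction}

\begin{lem}\label{stable}
For $\Pi$ as in Theorem \ref{fixed}, the group $G$ acts properly on $W\times\Pi$, with a quasi-projective geometric quotient.
\end{lem}

\begin{proof}
Let $G$ act on $H=\Hom(k^N\oplus k,Q)$ by $g\cdot u=g\circ u\circ(F(g)\oplus1)^{-1}$. Then \eqref{iota} defines an equivariant morphism $W\to\bP(H)$, whose image consists of lines spanned by injective maps. Linearize $\cO(N+1)$ by means of the embedding of $\bP(H)$ in the projective space of $H^{\otimes(N+1)}\otimes\det^q$.

We claim that every injective $u\in H$ is properly stable. Let $\chi$ be a nontrivial one-parameter subgroup of $G$, with weights $e_1,\dots,e_N$ on $k^N$. Put $e_0=0$, and set
$$e_+=\max_{0\le i\le N}e_i,\qquad \|e\|=\max_i|e_i|>0.$$
The weights of $\chi$ on $Q$ have absolute value at most $c\|e\|$. The weights of $F(\chi)\oplus1$ are $qe_0,\dots,qe_N$. Since $u$ does not kill the eigenspace of weight $qe_+$, it has a nonzero component of weight at most $c\|e\|-qe_+$. So the lowest weight of $u^{\otimes(N+1)}$ in $H^{\otimes(N+1)}\otimes\det^q$ is at most
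$$(N+1)c\|e\|-q\sum_{i=0}^N(e_+-e_i)\leq\big((N+1)c-q\big)\|e\|<0.$$
The first inequality uses $e_0=0$. The claim follows from the Hilbert--Mumford criterion.

The pullback of $\cN$ to $W$ is ample, because $W$ is affine over $\Gamma\times_{a,\cM}R$. Thus $W\times\Pi$ has a linearized ample line bundle, and it maps equivariantly to the properly stable locus of $\bP(H)$. By \cite[Proposition 2.18]{GIT}, all points of $W\times\Pi$ are properly stable for a suitable linearization. We conclude by \cite[Theorem 1.10, Corollary 2.5]{GIT}. These results hold in every characteristic, as explained in the appendices of \cite{GIT}.
\end{proof}

\begin{recollection}\label{lattices}
Let $K\supset k$ be an algebraically closed, spherically complete valued field with $|K^\times|=\mathbb R_{>0}$, and let $\cO_K$ be its valuation ring. Every discretely valued field over $k$ embeds in such a field. Every ultrametric norm on a finite dimensional $K$-vector space has an orthonormal basis. Hence $\cO_K$-lattices correspond bijectively to norms, and they form a complete metric space for the Goldman--Iwahori distance \cite{GI}
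$$d(\Lambda,\Lambda')=\sup_{v\neq0}\big|\log\|v\|_\Lambda-\log\|v\|_{\Lambda'}\big|.$$
Intersection with a fixed subspace is $1$-Lipschitz. If $\Lambda'=g\Lambda$, then $d(\Lambda,\Lambda')=\log\max(\|g\|,\|g^{-1}\|)$, for the operator norm attached to $\Lambda$. Therefore, on lattices in $K^N$, the map $\Lambda\mapsto Q(\Lambda)$ is $c$-Lipschitz, and the map
$$F:g\cO_K^N\mapsto F(g)\cO_K^N$$
is a bijection which multiplies distances by $q$.
\end{recollection}

The use of Frobenius on lattices to check a valuative criterion goes back to Drinfeld \cite{Dr2} and L.~Lafforgue \cite{L1}. Under \eqref{qlarge}, it reduces to a contraction argument.

\begin{lem}\label{banach}
Let $K$ be as in Recollection \ref{lattices}. Let $w\in W(K)$ be a point defined over a discretely valued subfield containing $k$, and assume that its image in $S$ lies in $S(\cO_K)$. Then $g\cdot w\in W(\cO_K)$ for some $g\in G(K)$.
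\end{lem}

\begin{proof}
Put $\rho=\tilde a(w)$, and let $\gamma\in\Gamma(K)$ be the image of $w$. Consider the set of lattices
$$\mathcal C=\{g^{-1}\cO_K^N\;:\;g\in G(K),\ g\rho\in R(\cO_K)\}.$$
Its elements are the extensions of $a(\gamma)$ to an $\cO_K$-point of $\cM$. It is nonempty by (C3).

The set $\mathcal C$ is closed. To see this, embed $R$ equivariantly as an open subscheme of a closed subscheme $\overline R$ of a representation of $G$. Choose an equivariant map $\phi$ from $\overline R$ to a second representation, with zero locus $\overline R-R$. The condition $g\rho\in R(\cO_K)$ means that $\|g\rho\|\leq1$ and $\|g\phi(\rho)\|=1$. Both norms are continuous functions of the lattice $g^{-1}\cO_K^N$.

Let $\Lambda\in\mathcal C$. By (C1), the corresponding extension of $a(\gamma)$ lifts uniquely to an extension $\gamma_\Lambda\in\Gamma(\cO_K)$ of $\gamma$. Put $\Psi(\Lambda)=\gamma_\Lambda^*b^*\cE$, viewed as a lattice in $K^N$ through the frame $\tilde b(w)=F(\rho)$. At the point $w$, the map \eqref{iota} is a $K$-linear injection
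$$(K^N\oplus K)\otimes\gamma^*\cN^{-1}\hookrightarrow Q\otimes_kK,$$
which does not depend on $\Lambda$. Since \eqref{iota} is locally split, the preimage of $Q(\Lambda)$ is
$$\big(\Psi(\Lambda)\otimes\gamma_\Lambda^*\cN^{-1}\big)\oplus\gamma_\Lambda^*\cN^{-1}.$$
Each summand is thus a $c$-Lipschitz function of $\Lambda$. Hence $\Psi$ is $2c$-Lipschitz.

Write $\Psi(\Lambda)=F(h)^{-1}\cO_K^N$ with $h\in G(K)$. As $b(\gamma_\Lambda)$ is an $\cO_K$-point of $\cM$, the point $F(h\rho)=F(h)F(\rho)$ lies in $R(\cO_K)$. The morphism $F:R\to R$ is finite, so $h\rho\in R(\cO_K)$. Thus $F^{-1}\circ\Psi$ maps $\mathcal C$ to itself. Its Lipschitz constant is at most $2c/q<1$, so it has a fixed point $g^{-1}\cO_K^N$. For this $g$, the point $(g,F(g))\cdot w$ lies in $\widetilde\Gamma(\cO_K)$. It lies in $W(\cO_K)$ because $W$ is closed.
\end{proof}

\subsection{Proof of Theorem \ref{fixed}}
For (1) we use Drinfeld's transversality argument \cite{Dr1}. By (C2), the map $\widetilde\Gamma\to R\times S$ given by $\tilde b$ is smooth of relative dimension $n+N^2$. If $u_i$ are \'etale coordinates on $R$, then $W$ is locally defined by the functions $u_i\circ\tilde b-u_i\circ F\circ\tilde a$. Since $dF=0$, their differentials relative to $S$ are linearly independent. So $W$ is smooth over $S$ of relative dimension $n+N^2$.

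Assertion (2) is Lemma \ref{stable} with $\Pi$ a point. For (3), it remains to check the valuative criterion of properness. A point of $(W\times\Pi)/G$ over a discretely valued field lifts to $W\times\Pi$ after a finite extension. Suppose that its image in $S$ is integral. By Lemma \ref{banach} and the properness of $\Pi$, a translate of the lift is integral over a larger valued field. Hence the original point is integral. \qed

\section{A compactification of the stack of shtukas}\label{sec_shtukas}

\subsection{Parabolic bundles}\label{parabolic}
Let $X$ be a smooth projective connected curve defined over $\bF_{q_0}$. Let $D\subset X(\bF_{q_0})$ be a nonempty set, put $U=X-D$, and fix $r\geq2$. Let $\Bun$ be the smooth stack of rank $r$ vector bundles on $X$ with a complete flag in the fibre at each point of $D$.

Fix $m\geq r$ prime to $p$, and let $\cX$ be the $m$-th root stack of $X$ along $D$. Giving the flags the weights $0,1/m,\dots,(r-1)/m$ identifies $\Bun$ with an open and closed substack of the stack of vector bundles on $\cX$ \cite{Bor}. In this section all bundles, $\Hom$ groups and $\Ext$ groups are taken on $\cX$. We multiply degrees by $m$, so that they are integers, and we put $\kappa=\max(0,\deg\omega_\cX)$.

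A \emph{polygon} is a sequence $P=(P_0,\dots,P_r)$ of integers with $P_0=0$. We put
$$\delta(P)=\min_{0<s<r}(2P_s-P_{s-1}-P_{s+1}).$$
Let $\Bun^{\leq P}\subset\Bun$ classify the bundles of degree $P_r$ whose subsheaves of rank $s$ have degree at most $P_s$, for every $s$. It is a quasi-compact open substack.

The stack $\Bun^{\leq P}$ has the form $[R/\GL_N]$ required in \ref{setting}. Indeed, the usual Quot construction writes it as the quotient by $\GL_{N-1}$ of a quasi-projective scheme with a linearized ample line bundle. The $\mathbb G_m$-torsor of this line bundle is quasi-affine, and we induce it from $\GL_{N-1}\times\mathbb G_m$ to $\GL_N$.

\subsection{Removing one stratum}\label{stratum}
Let $P$ be a polygon with $\delta(P)>\kappa$, and let $0<s<r$. Let $P'$ be obtained from $P$ by replacing $P_s$ with $P_s-1$. Let $\Sigma$ be the stack of exact sequences of vector bundles
$$0\to A\to V\to B\to0$$
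with $V\in\Bun^{\leq P}$ and $A$ of rank $s$ and degree $P_s$. Since $\cX$ is a curve, $\Sigma$ is smooth over the stack of pairs $(A,B)$.

\begin{lem}\label{closed}
At every geometric point of $\Sigma$ we have $\Hom(A,B)=0$ and $\Ext^1(B,A)=0$, and $A$ is the only subsheaf of $V$ of rank $s$ and degree $P_s$. The map $\Sigma\to\Bun^{\leq P}$ is a closed immersion, with complement $\Bun^{\leq P'}$ and normal spaces $\Ext^1(A,B)$.
\end{lem}

\begin{proof}
A quotient bundle of $A$ of rank $j$ has degree at least $P_s-P_{s-j}$. A subsheaf of $B$ of rank $j$ has degree at most $P_{s+j}-P_s$. By the concavity of $P$,
$$\mu_{\min}(A)\geq P_s-P_{s-1}>P_{s+1}-P_s+\kappa\geq\mu_{\max}(B)+\kappa.$$
So $\Hom(A,B)$ and $\Ext^1(B,A)=\Hom(A,B\otimes\omega_\cX)^\vee$ vanish. Any subsheaf $A'\subset V$ of rank $s$ and degree $P_s$ is saturated, and obeys the same slope bound as $A$. Thus $A'\to B$ is zero and $A'=A$.

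As these subsheaves are all saturated, $\Sigma\to\Bun^{\leq P}$ is a relative Quot scheme, hence proper. It is injective on geometric points, and it is unramified because $\Hom(A,B)=0$. So it is a closed immersion. Its complement is $\Bun^{\leq P'}$ by definition. The map $\Ext^1(V,V)\to\Ext^1(A,B)$ is surjective, and its kernel consists of the first order deformations of $V$ to which $A$ lifts. This gives the normal space.
\end{proof}

\begin{construction}\label{langton}
Let $\pi:\cB\to\Bun^{\leq P}$ be the blow-up along $\Sigma$, and let $E\subset\cB$ be the exceptional divisor. Both $\cB$ and $E$ are smooth. On $\cX\times\cB$, put
$$V^+=\ker\big(V\to B|_{\cX\times E}\big).$$
This is a vector bundle, equal to $V$ away from $E$. It defines a morphism $\lambda:\cB\to\Bun$. This is Langton's elementary modification \cite{La}, performed on a blow-up as in Bertram's work \cite{Be}.
\end{construction}

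\begin{prop}\label{smooth_langton}
The morphism $\lambda$ is smooth and takes values in $\Bun^{\leq P'}$.
\end{prop}

\begin{proof}
Away from $E$, the map $\lambda$ is an isomorphism onto $\Bun^{\leq P'}$. Over $E$ there is an exact sequence
$$0\to B\otimes\cO_E(-E)\to V^+|_{\cX\times E}\to A\to0.$$
Let $E^\times\to E$ be the $\mathbb G_m$-torsor of nonzero normal vectors to $\Sigma$. It trivializes $\cO_E(-E)$. Over $E^\times$, the class of the above extension is, up to sign, the tautological normal vector in $\Ext^1(A,B)$. Indeed, let $t$ be a local equation of $E$. In bases adapted to $A$, passing from $V$ to $V^+$ changes the transition matrices by
$$\begin{pmatrix}g_{11}&g_{12}\\ tg_{21}&g_{22}\end{pmatrix}\longmapsto\begin{pmatrix}g_{11}&tg_{12}\\ g_{21}&g_{22}\end{pmatrix},$$
and $g_{21}$ modulo $t$ represents both classes.

At a geometric point of $E$, the bundle $V^+$ is therefore a nonsplit extension of $A$ by $B$, while $V\simeq A\oplus B$ by Lemma \ref{closed}. Let $C\subset V^+$ be a subsheaf of rank $j$. The direct sum of its image in $A$ and of $C\cap B$ is a subsheaf of $V$ with the same rank and degree. Hence $\deg C\leq P_j$. If $j=s$ and equality holds, this subsheaf is $A$ by Lemma \ref{closed}. Then $C$ splits the extension, which is impossible. So $V^+\in\Bun^{\leq P'}$.

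Let $\mathcal P$ be the stack of pairs $(A,B)$ with $\Hom(A,B)=0=\Ext^1(B,A)$. Let $\mathcal T\to\mathcal P$ be the vector bundle with fibres $\Ext^1(A,B)$. It classifies the extensions $0\to B\to V^+\to A\to0$. The map from $\mathcal T$ to the stack of bundles $V^+$ is open in a relative Quot scheme. It is smooth because the obstruction space $\Ext^1(B,A)$ vanishes. Now $E^\times$ is open in $\Sigma\times_{\mathcal P}\mathcal T$, and $\Sigma\to\mathcal P$ is smooth. Hence $E^\times\to\mathcal T$ is smooth, and so is $\lambda|_E$. As $\cB$ is smooth, the tangent map criterion, applied in a smooth chart of $\Bun$, shows that $\lambda$ is smooth along $E$.
\end{proof}

\subsection{The correspondence}
Put $S=U\times U$. The Hecke stack over $S$ classifies the diagrams $V\subset V_1\supset V'$ of objects of $\Bun$, where $V_1/V$ and $V_1/V'$ are line bundles on the graphs of the two given points of $U$. Its two maps to $\Bun\times S$, given by $V$ and by $V'$, are towers of two $\bP^{r-1}$-bundles.

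For a power $q$ of $q_0$, let $\Sht$ classify these diagrams together with an isomorphism $F(V)\simeq V'$. This is the stack of Drinfeld shtukas for $X_{\bF_q}$ with Iwahori level at $D$. It is a Deligne--Mumford stack \cite{Dr1}. For an open substack $\cM\subset\Bun$, let $\Sht_\cM\subset\Sht$ be the locus where $V\in\cM$.

\begin{prop}\label{correspondence}
Let $P$ be a polygon with $\delta(P)>\kappa+2$, and put $\cM=\Bun^{\leq P}$. There is a correspondence $(\Gamma,a,b)$ over $S=U\times U$ satisfying {\rm(C1)}, {\rm(C2)} and {\rm(C3)} with $n=2r-2$, such that for every power $q$ of $q_0$ the associated stack $Z$ contains $\Sht_\cM$ as an open substack.
\end{prop}

\begin{proof}
For $j\geq0$, let $P+j$ be obtained by adding $j$ to $P_1,\dots,P_{r-1}$. We pass from $P+j$ to $P$ in $j$ rounds, each of which lowers these $r-1$ entries by one in turn. Every polygon met on the way has $\delta\geq\delta(P)-2>\kappa$. So Construction \ref{langton} applies at every step.

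Let $P^{(0)},\dots,P^{(\nu)}$ be the resulting sequence from $P+m$ to $P$. Let
$$\Bun^{\leq P^{(i-1)}}\xleftarrow{\ \pi_i\ }\cB_i\xrightarrow{\ \lambda_i\ }\Bun^{\leq P^{(i)}}$$
be the corresponding maps. Let $\Gamma_0$ be the open part of the Hecke stack where $V\in\cM$. For a subsheaf $C\subset V'$ we have $\deg C\leq\deg(C\cap V)+m$. So $V'$ defines a map $b_0:\Gamma_0\to\Bun^{\leq P^{(0)}}$. Inductively, let $\Gamma_i$ be the fibre product of $b_{i-1}$ and $\pi_i$, and let $b_i$ be the composite of $\Gamma_i\to\cB_i$ with $\lambda_i$. Put $\Gamma=\Gamma_\nu$ and $b=b_\nu$, and let $a$ be given by $V$.

The maps $\Gamma_0\to\cM\times S$ and $\Gamma_i\to\Gamma_{i-1}$ are projective, which gives (C1). Suppose that $\Gamma_{i-1}\to\Bun^{\leq P^{(i-1)}}\times S$ is smooth of relative dimension $2r-2$, as it is for $i=1$. Then so is its base change $\Gamma_i\to\cB_i\times S$. By Proposition \ref{smooth_langton}, $\lambda_i$ is smooth, and it has relative dimension $0$ because it is birational. This gives (C2) by induction.

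For (C3), take a point of $\cM$ over the fraction field of a discrete valuation ring $\cO$. The underlying bundle extends to the regular surface $X_\cO$, and the flags extend too. We get an $\cO$-point of $\Bun^{\leq P+j}$ for some $j$. At each step from $P+j$ to $P$, we lift the point through the proper map $\pi$ and apply $\lambda$. This does not change the generic point, and it ends with an $\cO$-point of $\cM$.

Finally, $\Gamma\to\Gamma_0$ is an isomorphism over the open locus where $V'\in\cM$, and there $b$ is given by $V'$. The preimage of this locus in $Z$ is $\Sht_\cM$.
\end{proof}

\section{Cohomology of shtukas in a fixed truncation}\label{sec_cohomology}

We keep $X$, $D$, $U$ and $r$ as in \ref{parabolic}. In this section, degrees and slopes are the usual ones for bundles on $X$. The superscript $\leq\mu$ denotes a bound on the Harder--Narasimhan polygon of the $\mathrm{PGL}_r$-bundle attached to $V$. Let $\overline\eta$ be a geometric generic point of $S=U\times U$, and let $\mathcal G$ be the absolute Galois group of the function field of $S_{\bF_q}$. An element $\gamma\in\mathcal G$ has two images $\gamma_1,\gamma_2$ in $\pi_1(U_{\bF_q})$.

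\begin{recollection}[V.~Lafforgue]\label{excursion}
Let $\Xi$ be the group generated by an id\`ele of $X_{\bF_q}$ of nonzero degree. Let $\mathcal A$ be the finite dimensional space of $\Xi$-invariant $\Ql$-valued cusp forms for $\GL_r$ of principal level $D$. Let $\Sht_D$ be the stack of shtukas with principal level $D$. It is a torsor over $\Sht$ under the finite group $I\subset\prod_D\GL_r(\bF_q)$ of upper triangular matrices. Put
$$H^{\leq\mu}=H^{2r-2}_c\big((\Sht_D^{\leq\mu}/\Xi)_{\overline\eta},\Ql(r-1)\big).$$
We use the following facts from \cite{VL1}; see also \cite[Theorem 1.1, Proposition 1.3, Definition 1.5]{VL2}. The two factors of $S$ are ordered so that the first corresponds to the standard representation.
\begin{enumerate}
\item There are a $\mathcal G$-stable subspace $H^{\mathrm{Hf}}\subset\varinjlim_\mu H^{\leq\mu}$ and Hecke equivariant creation and annihilation maps
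$$C^\sharp:\mathcal A\to H^{\mathrm{Hf}},\qquad C^\flat:H^{\mathrm{Hf}}\to\mathcal A.$$
\item The creation map is defined on each truncation. It is given by the classes of the cycles $\{V\subset V_1\supset V\}$, for $V$ defined over $\bF_q$, followed by the specialization map from the diagonal of $S$ to $\overline\eta$. In particular, if $\phi\in\mathcal A$ is supported on bundles $\leq\mu$, then $C^\sharp\phi$ lies in the image of $H^{\leq\mu}$.
\item The operators $C^\flat\gamma C^\sharp$, for $\gamma\in\mathcal G$, belong to the commutative algebra of excursion operators, which commutes with the Hecke algebra. A common eigenvector $\phi$ of the excursion operators determines a semisimple representation $\sigma$ of $\pi_1(U_{\bF_q})$ of rank $r$. It matches the unramified Hecke eigenvalues of $\phi$, and
$$C^\flat\gamma C^\sharp\phi=\operatorname{tr}\sigma(\gamma_1\gamma_2^{-1})\cdot\phi.$$
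\end{enumerate}
\end{recollection}

The next statement is known from \cite{L2} for a large enough truncation. We record a proof which makes clear that the truncation does not depend on $q$.

\begin{prop}\label{occurs}
There are quasi-compact open substacks $\cM_0,\dots,\cM_{r-1}$ of $\Bun$, each consisting of bundles of a single degree, with the following property. Let $q$ be any power of $q_0$. Let $\cL$ be a geometrically irreducible local system of rank $r$ on $U_{\bF_q}$, with finite order determinant and unipotent local monodromy along $D$. Then for some $d$, the representation $(\cL\boxtimes\cL^\vee)(1-r)$ of $\mathcal G$ is a subquotient of $H^{2r-2}_c((\Sht_{\cM_d})_{\overline\eta},\Ql)$.
\end{prop}

\begin{proof}
We first recall Harder's bound on the support of cusp forms \cite{Ha}. Suppose that two consecutive Harder--Narasimhan slopes of $V$ differ by more than $2g(X)-2+|D|$, and let $A\subset V$ be the corresponding step of the filtration. Then
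$$H^1\big(X,\mathcal Hom(V/A,A)(-D)\big)=0.$$
So the value at $V$ of a form of level $D$ equals its constant term along the parabolic subgroup defined by $A$. Cusp forms therefore vanish at $V$. Hence there is a $\mu$, independent of $q$ and $\Xi$, such that all of $\mathcal A$ is supported on bundles $\leq\mu$. Let $\cM_d\subset\Bun$ be the locus where the underlying bundle has degree $d$ and is $\leq\mu$.

By \cite{L2}, $\cL$ corresponds to a cuspidal automorphic representation with central character of finite order, compatibly with the local Langlands correspondence. Choose $\Xi$ in the kernel of the central character. Since the inertia groups at $D$ act unipotently, the local components at $D$ are subquotients of unramified principal series. Hence they have Iwahori-fixed vectors \cite{Bo}. So the space of $I$-invariant forms in $\mathcal A$ with the Hecke eigenvalues of $\cL$ is nonzero. It is stable under the excursion operators, and we choose a common eigenvector $\phi$ in it. By Chebotarev's theorem, the associated representation $\sigma$ is that of $\cL$.

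By Recollection \ref{excursion}(2) and averaging over $I$, the class $C^\sharp\phi$ lifts to an element
$$u\in(H^{\leq\mu})^I=H^{2r-2}_c\big((\Sht^{\leq\mu}/\Xi)_{\overline\eta},\Ql(r-1)\big).$$
The $\mathcal G$-module generated by $u$ is finite dimensional and maps to $H^{\mathrm{Hf}}$. By Recollection \ref{excursion}(3), it has $\gamma\mapsto\operatorname{tr}\sigma(\gamma_1\gamma_2^{-1})$ as a matrix coefficient. This function is also a nonzero matrix coefficient of the irreducible representation $\cL\boxtimes\cL^\vee$, which is therefore a subquotient of $(H^{\leq\mu})^I$.

Finally, tensoring with powers of a degree one line bundle shows that $\Sht^{\leq\mu}/\Xi$ is a finite disjoint union of copies of the $\Sht_{\cM_d}$ with $0\leq d<r$.
\end{proof}

\section{From stacks to smooth projective families}\label{sec_slicing}

In this section $Z\to S$ is as in Theorem \ref{fixed}. The first statement is the slicing argument of Kresch and Vistoli \cite{KV}, applied to all linear sections at once.

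\begin{prop}\label{slicing}
There are an open subset $\Omega\subset\bA^M_S$ which surjects onto $S$, a smooth projective morphism $g:Y\to\Omega$ of relative dimension $n$, and a proper surjective $\Omega$-morphism $h:Y\to Z\times_S\Omega$.
\end{prop}

\begin{proof}
Let $\overline G=\bP(\mathrm{Mat}_N\oplus k)$, with $G$ acting by left multiplication on matrices. It contains $G$ as a dense open subset. Put $\Pi=\overline G^{\,n+1}$ and $e=\dim\Pi$. Let $\Pi^\circ\subset\Pi$ be the open set of tuples with at least one entry in $G$. Its complement has codimension $n+1$.

By Theorem \ref{fixed}, $T=(W\times\Pi)/G$ is projective over $S$. Let $T^\circ\subset T$ be the image of $W\times\Pi^\circ$. It is covered by open subsets isomorphic to $W\times\overline G^{\,n}$. So $T^\circ$ is smooth over $S$ of relative dimension $n+e$. It represents the stack $[(W\times\Pi^\circ)/G]$, and hence maps to $Z$. All stabilizers are finite, so the fibres of $T-T^\circ$ over $S$ have dimension at most $n+e-(n+1)=e-1$.

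Embed $T$ in a projective space over $S$, and let $\bA^M_S$ parametrize the $e$-tuples of linear forms. Let $\Omega$ be the set of tuples whose zero locus in the corresponding fibre of $T$ lies in $T^\circ$ and is cut out transversally. It is open since $T$ is proper over $S$. It meets every fibre of $\bA^M_S\to S$, by the dimension bound above and Bertini's theorem. The universal zero locus $Y\subset T^\circ\times_S\Omega$ is smooth and projective over $\Omega$, of relative dimension $n$.

The induced map $h:Y\to Z\times_S\Omega$ is proper, because $Z$ is separated. For a geometric point $w$ of $W$, the map $\{w\}\times\Pi\to T$ is proper with finite fibres. Its image has dimension $e$, so it meets the zero locus of any $e$ linear forms. Hence $h$ is surjective.
\end{proof}

All these objects descend to a finite field, over which we state the next lemma.

\begin{lem}\label{weights}
Let $Z'\subset Z$ be an open Deligne--Mumford substack. Let $\cF$ be a geometrically irreducible local system on $S$, pure of weight $n$. Assume that its generic stalk is a subquotient of the $H^n_c$ of the geometric generic fibre of $Z'$. Then $\cF|_\Omega$ is a subquotient of $R^ng_*\Ql$.
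\end{lem}

\begin{proof}
Let $\overline\omega$ be a geometric generic point of $\Omega$, and let $Y'\subset Y$ be the preimage of $Z'$. The function field of $\Omega$ is purely transcendental over that of $S$, so $\cF_{\overline\omega}$ is an irreducible Galois representation.

The map $Y'_{\overline\omega}\to Z'_{\overline\omega}$ is proper and surjective, and both sides are smooth of pure dimension $n$. By Poincar\'e duality, $h^*$ followed by the trace is multiplication by a positive rational number on each connected component of $Z'_{\overline\omega}$. So $h^*$ is injective on $H^n_c$. Thus $\cF_{\overline\omega}$ is a subquotient of the middle term of the exact sequence
$$H^{n-1}\big((Y-Y')_{\overline\omega},\Ql\big)\to H^n_c(Y'_{\overline\omega},\Ql)\to H^n(Y_{\overline\omega},\Ql).$$
The first term is the generic stalk of a sheaf of weights at most $n-1$ \cite[3.3.1]{De}. So $\cF_{\overline\omega}$ is a subquotient of the last term. This proves the lemma, since $\cF|_\Omega$ and $R^ng_*\Ql$ are lisse on the normal connected scheme $\Omega$.
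\end{proof}

The last ingredient is a special case of Tamagawa's unramified version of the theorem of Rumely and Moret-Bailly \cite{Ta}. We include a proof.

\begin{lem}\label{skolem}
Let $U$ be a smooth connected affine curve over $k$. Let $\Omega\subset\bA^M_U$ be an open subset which surjects onto $U$. Then there are a finite \'etale surjective morphism $U'\to U$ and a $U$-morphism $U'\to\Omega$.
\end{lem}

\begin{proof}
We may assume $M\geq1$. Choose $v_0\in k^M$ such that $U\times\{v_0\}$ meets $\Omega$. Only finitely many $u\in U(k)$ satisfy $(u,v_0)\notin\Omega$. Choose $v_1\neq v_0$ such that $(u,v_1)\in\Omega$ for all of them. Restricting to the line through $v_0$ and $v_1$, we reduce to the case $M=1$.

Let $h_1,\dots,h_t\in\cO(U)[z]$ generate the ideal of the complement of $\Omega$. Put $h=\sum_iz^{i\nu}h_i$, where $\nu$ exceeds all their degrees. Then $h$ vanishes outside $\Omega$, and it is nonzero on every fibre. Let $H(z_0,z_1)$ be its homogenization, with $z=z_1/z_0$, and let $d$ be its degree.

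The subscheme $\Delta\subset\bP^1_U$ defined by $z_0H=0$ is finite over $U$. It is thus affine of dimension one and of finite type over $\overline{\bF}_p$, so its Picard group is torsion. By Serre vanishing, there are $e>d$ and a form $w$ of degree $e$, with coefficients in $\cO(U)$, which has no zero on $\Delta$. Let $U'\subset\bP^1_U$ be defined by
$$z_1z_0^{\,p(e-d)-1}H^p+w^p=0.$$
Then $U'$ surjects onto $U$ and is disjoint from $\Delta$. So it is contained in $\Omega$ and is finite over $U$. The derivative of its affine equation with respect to $z$ is $h^p$, which is invertible on $U'$. Hence $U'\to U$ is \'etale.
\end{proof}

\section{Smooth geometric origin}\label{sec_proofs}

\begin{recollection}\label{weil}
We use the following facts about a smooth connected curve $U$ over $k$.
\begin{enumerate}
\item For $f:Y\to U$ smooth and projective, each $R^if_*\Ql$ is semisimple \cite[3.4.13]{De}.
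\item An irreducible local system on $U$ whose class is fixed by a power of Frobenius descends, over some finite field, to a local system with finite order determinant \cite[1.3.4, 1.3.14]{De}. In particular, its local monodromies are quasi-unipotent, by Grothendieck's monodromy theorem.
\item On a model of $U$ over a finite field, the Frobenius eigenvalues of an irreducible local system with finite order determinant are Weil numbers of weight $0$ \cite[Th\'eor\`eme VII.6]{L2}.
\end{enumerate}
\end{recollection}

\begin{prop}\label{unipotent}
Let $U$ be a smooth connected affine curve over $k$. Let $\cL$ be an irreducible local system of rank $r$ on $U$ whose class is fixed by a power of Frobenius and whose local monodromies at infinity are unipotent. Then $\cL$ satisfies condition {\rm(3)} of Theorem \ref{thm_2}.
\end{prop}

\begin{proof}
Let $X$ be the smooth compactification of $U$, and put $D=X-U$. Choose $q_0$ such that $X$ and the points of $D$ are defined over $\bF_{q_0}$, and such that $\cL$ descends to $\bF_{q_0}$ with finite order determinant. If $r=1$, then $\cL$ has finite order and a finite \'etale cover does the job. We assume $r\geq2$, and put $n=2r-2$ and $S=U\times U$.

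Let $\cM_0,\dots,\cM_{r-1}$ be given by Proposition \ref{occurs}. Each of them lies in some $\Bun^{\leq P}$ with $\delta(P)>\kappa+2$. Proposition \ref{correspondence} gives $r$ correspondences, none of which depends on $q$. We now choose a power $q$ of $q_0$ such that Theorem \ref{fixed} applies to all of them.

The local system $\cF=(\cL\boxtimes\cL^\vee)(1-r)$ on $S_{\bF_q}$ is geometrically irreducible and pure of weight $n$. By Proposition \ref{occurs}, it occurs in the $H^n_c$ of the generic fibre of some $\Sht_{\cM_d}$. This stack is open in the stack $Z$ attached to the $d$-th correspondence. Let $g:Y\to\Omega$ be given by Proposition \ref{slicing} for this $Z$. By Lemma \ref{weights}, $\cF|_\Omega$ is a subquotient of $R^ng_*\Ql$.

Return to $k$ and fix $y\in U(k)$. Apply Lemma \ref{skolem} to the part of $\Omega$ over $U\times\{y\}$. We get a finite \'etale surjection $\nu:U'\to U$ and a map $U'\to\Omega$ lifting $(\nu,y)$. Let $g':Y'\to U'$ be the pullback of $g$. By proper base change, $\nu^*\cL\otimes\cL_y^\vee$ is a subquotient of $R^ng'_*\Ql$, and hence so is $\nu^*\cL$.

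The morphism $f=\nu\circ g':Y'\to U$ is smooth and projective of relative dimension $n$. The sheaf $\cL\subset\nu_*\nu^*\cL$ is a subquotient of $R^nf_*\Ql$. It is a direct summand by Recollection \ref{weil}(1).
\end{proof}

\subsection{Proof of Theorem \ref{thm_2}}\label{proof_geom}
Clearly (3) implies (1). Assume (1). The family descends to a finite field, whose Frobenius permutes the finitely many irreducible constituents of $\bigoplus_iR^if_*\Ql$. A power of it fixes them all, and this gives (2).

Assume (2). The irreducible constituents of $\cL$ also satisfy (2), so the local monodromies of $\cL$ are quasi-unipotent. Let $\nu:U'\to U$ be a connected finite \'etale Galois cover which trivializes a lattice of $\cL$ modulo $\ell^2$. A root of unity congruent to $1$ modulo $\ell^2$ equals $1$. So $\nu^*\cL$ has unipotent local monodromies.

Write $\nu^*\cL=\bigoplus_i\cL_i$ with $\cL_i$ irreducible of rank $r_i$. Each $\cL_i$ is fixed by a power of Frobenius. Proposition \ref{unipotent} gives a smooth projective family $Y_i\to U'$ of relative dimension $2r_i-2$ which has $\cL_i$ as a summand of its middle cohomology. Put
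$$Y=\coprod_iY_i\times\bP^{2(r-r_i)},$$
and let $f:Y\to U$ be the composite map. By the K\"unneth formula, $\nu_*\nu^*\cL$ is a direct summand of $R^{2r-2}f_*\Ql$. Hence so is $\cL$. \qed

\medskip
We now descend to finite fields.

\begin{thm}\label{arithmetic}
Let $U$ be a smooth connected affine curve over a finite field, and let $\cL$ be an irreducible local system on $U$. Assume that at some closed point $x$, some Frobenius eigenvalue of $\cL$ is a Weil $|k(x)|$-number of weight $w$. Then there are a smooth projective morphism $f:Y\to U$, an integer $j$ and an injection $\cL\hookrightarrow R^{w+2j}f_*\Ql(j)$.
\end{thm}

\begin{proof}
Let $\bF_q$ be the field of constants of $U$, and put $n=2\operatorname{rk}\cL-2$. The pullback of $\cL$ to $U_k$ is semisimple and fixed by Frobenius, so Theorem \ref{thm_2} applies to it. The resulting family descends to $U_{\bF'}$ for a finite extension $\bF'/\bF_q$. Composing with $U_{\bF'}\to U$, we get a smooth projective morphism $f_0:Y_0\to U$ such that
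$$\Hom_{U_k}(\cL,R^nf_{0*}\Ql)\neq0.$$
Let $\alpha$ be an eigenvalue of the geometric Frobenius on this space. Let $\chi_\alpha$ be the rank one sheaf on $\operatorname{Spec}\bF_q$ with eigenvalue $\alpha$. An eigenvector is a nonzero map $\cL\otimes\chi_\alpha\to R^nf_{0*}\Ql$, and it is injective because $\cL$ is irreducible. Comparing eigenvalues at $x$ and using the Weil conjectures, we see that $\alpha$ is a Weil $q$-number of weight $n-w$.

For large $j$, the number $\beta=q^j/\alpha$ is an algebraic integer of weight $v=2j-n+w\geq1$. It occurs in an abelian variety, by the following standard argument \cite{Mi}. By Honda's theorem \cite{Ho}, $\beta$ is a Frobenius eigenvalue on the $H^1$ of an abelian variety over $\bF_{q^v}$. Let $A$ be its Weil restriction to $\bF_q$. A $v$-th root of $\beta$ is an eigenvalue on $H^1(A_k,\Ql)$, so $\chi_\beta$ embeds in $H^v(A^v_k,\Ql)$.

Put $Y=Y_0\times A^v$, and let $f:Y\to U$ be the projection. By the K\"unneth formula, $\cL(-j)=\cL\otimes\chi_\alpha\otimes\chi_\beta$ embeds in $R^{n+v}f_*\Ql$, and $n+v=w+2j$.
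\end{proof}

\subsection{Proof of Theorem \ref{thm_1} and Corollary \ref{cor_1}}\label{proof_arith}
By Recollection \ref{weil}(3), Theorem \ref{thm_1} is a case of Theorem \ref{arithmetic} with $w=0$. In Corollary \ref{cor_1}, the representation $M$ is an irreducible local system on the spectrum of the ring of $\Sigma$-integers, which is a smooth affine curve. At a place of good reduction of $V$, its Frobenius eigenvalues are Weil numbers of weight $i$. So Theorem \ref{arithmetic} applies with $w=i$. \qed

\end{document}
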